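\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Analyticity of the Nazarov--Sodin density of smooth Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
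\maketitle

\begin{abstract}
For a large class of smooth planar Gaussian fields $f$, we show that the number of components per unit area of $\{f\ge\ell\}$ and of $\{f=\ell\}$, as well as the percolation density, are analytic functions of $\ell$ on $\R\setminus\{0\}$. The class contains the Bargmann--Fock field and the non-monochromatic band-limited waves, for which at most one derivative was known. For the random plane wave we obtain infinite differentiability. The main step, valid in every dimension, is that the probability of a topological event in a region of volume $n$ extends to a fixed disk of complex levels, where it is at most exponential in $n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

\textbf{Motivation and main results.} Let $f$ be a smooth, centered, stationary Gaussian field on $\R^d$, $d\ge2$, with covariance $\kappa(x)=\Ex[f(0)f(x)]$. A \emph{contour} at level $\ell$ is a compact connected component of $\{f=\ell\}$. Its \emph{type} consists of its homeomorphism class and of the sign of $f-\ell$ immediately inside it. For a set $\cT$ of types we define
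$$c_\cT(\ell):=\lim_{L\to\infty}L^{-d}\,\Ex\big[\#\{\text{contours at level $\ell$ in $(0,L)^d$ with type in $\cT$}\}\big].$$
Counting all contours gives the \emph{level set density} $c_{LS}(\ell)$. Counting those of positive sign gives the \emph{excursion set density} $c_{ES}(\ell)$, since these are the outer boundaries of the bounded components of $\{f\ge\ell\}$. The number $c_{LS}(0)$ is the constant of Nazarov \& Sodin \cite{NS1,NS2}, and its refinement by topological type goes back to Sarnak \& Wigman \cite{SW}. We also consider the \emph{percolation density}
$$\theta(\ell):=\Pr[0\text{ lies in an unbounded component of }\{f\ge\ell\}].$$

Following Bogomolny \& Schmit \cite{BS}, planar excursion sets are expected to behave like Bernoulli percolation, with $\ell=0$ as the critical point. That percolation does set in at $\ell=0$ was proved by Rivera \& Vanneuville \cite{RV} for the Bargmann--Fock field, and by Muirhead, Rivera \& Vanneuville \cite{MRV} in great generality. In this analogy $c_{ES}$ is the number of clusters per vertex, that is, the free energy of the model. One therefore wants to know whether it can be singular at a level other than $0$. For Bernoulli percolation, singularities away from the critical point were ruled out by Kesten \cite{Kes} and Georgakopoulos \& Panagiotis \cite{GP}. The same was done for the lattice Gaussian free field by Panagiotis \& Severo \cite{PS}.

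Much less is known for smooth fields. Beliaev, McAuley \& Muirhead proved that in the plane $c_{ES}$ and $c_{LS}$ are absolutely continuous \cite{BMM1}, and that they are $C^1$ under a four-arm hypothesis which holds for the Bargmann--Fock field \cite{BMM2}. Muirhead \& Wigman \cite{MW} proved that $\theta$ is continuous in the supercritical phase of band-limited waves. We are not aware of any result giving a second derivative for these fields. In this article we establish analyticity.

We consider fields with a spectral density, $\kappa(x)=\int e^{i\xi\cdot x}\rho(\xi)\,d\xi$. We call $f$ \emph{admissible} if, for some constants $c,C>0$, one of the following holds:
\begin{itemize}
\item[(A)] $c\,e^{-C|\xi|^\gamma}\le\rho(\xi)\le Ce^{-c|\xi|^\gamma}$ for some $\gamma>1$;
\item[(B)] $\rho$ is bounded, has compact support, and is at least $c$ on some ball;
\item[(C)] $c\,e^{-C|\xi|^\gamma}\le\rho(\xi)\le C(1+|\xi|)^{-d-9}$ for some $\gamma\in(0,1)$.
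\end{itemize}
Class (A) contains the Bargmann--Fock field $\kappa(x)=e^{-|x|^2/2}$, the local limit of Kostlan polynomials. Class (B) contains the band-limited waves $\rho=\mathbf 1_{\{\alpha\le|\xi|\le1\}}$, $0\le\alpha<1$, of \cite{SW}. Class (C) contains the Mat\'ern fields $\rho=(1+|\xi|^2)^{-\nu}$ with $2\nu\ge d+9$. Correlations need not be positive. Let $\pi_\ell(r)$ be the probability that $\{f\ge\ell\}$ connects $[-r,r]^d$ to the boundary of $[-2r,2r]^d$, and set
$$\ell_*:=\inf\big\{\ell>0:\ \liminf_{r\to\infty}\pi_\ell(r)=0\big\}.$$

\begin{theorem}\label{thm:main}
Let $f$ be an admissible field on $\R^d$, $d\ge2$. Then $\theta$ and all the densities $c_\cT$ are analytic on $\R\setminus[-\ell_*,\ell_*]$.
\end{theorem}

In the plane we use the following result of \cite{MRV}. Let $f$ be isotropic with polynomially decaying covariance, and either admissible or the random plane wave. Then, for every $\ell>0$, the probability that $\{f\ge-\ell\}$ crosses a $2R\times R$ rectangle lengthwise tends to $1$ along a sequence $R\to\infty$. (The non-degeneracy hypotheses of \cite{MRV} hold whenever the spectral support has an interior point.) Applying this to $-f$ and gluing a bounded number of crossings into a circuit gives $\ell_*=0$.

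\begin{corollary}\label{cor:main}
Let $f$ be an isotropic admissible field on $\R^2$ with polynomially decaying covariance, for instance one of the three examples above. Then $c_{ES}$, $c_{LS}$ and $\theta$ are analytic on $\R\setminus\{0\}$.
\end{corollary}

For the Bargmann--Fock field in dimension $d\ge3$, the sharpness theorem of Severo \cite{Sev} identifies $\ell_*$ with the percolation threshold. We do not treat the levels in $(-\ell_*,\ell_*)$, at which both phases percolate.

Theorem~\ref{thm:main} rests on an estimate that involves no percolation. A \emph{cell} is a cube $j+[0,1]^d$ with $j\in\Z^d$. We identify a finite set $S$ of cells with its union, and write $|S|$ for the number of cells. A \emph{site} of $S$ is a pair $(\tau,y)$, where $\tau$ is a closed face of a cell of $S$, of any dimension from $0$ to $d$, and $y\in\tau$. A $C^2$ function $g$ is \emph{regular on $S$} if there is no site $(\tau,y)$ such that $g$ and all its first derivatives along $\tau$ vanish at $y$. A \emph{topological functional on $S$} is a map $H$, defined on the functions regular on $S$, which is constant on every line segment of such functions.

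\begin{theorem}\label{thm:growth}
Let $f$ be admissible and $\ell_0>0$. There exist $\delta>0$ and $C<\infty$ such that, for every finite non-empty set of cells $S$ and every topological functional $H$ on $S$ with $|H|\le1$, the function $\ell\mapsto\Ex[H(f-\ell)]$ extends holomorphically to the disk $\{|z-\ell_0|<\delta\}$, where it is bounded by $C^{|S|}$.
\end{theorem}

The random plane wave, $\kappa(x)=J_0(|x|)$, has a singular spectral measure and is not admissible. For this field we do not obtain analyticity, but a simpler form of the argument gives the following.

\begin{theorem}\label{thm:smooth}
For the random plane wave, $c_{ES}$, $c_{LS}$ and $\theta$ are $C^\infty$ on $\R\setminus\{0\}$.
\end{theorem}

\medskip
\noindent\textbf{About the proof.} The scheme is that of \cite{PS}. There, a change of level is rewritten as a change of the Gaussian density, which makes sense for complex levels. The observable is then decomposed according to a size, the capacity, that governs both the growth $e^{Ct^2N}$ in the imaginary direction and the decay $e^{-cN}$ on the real line. In class (C) the shift used in \cite{PS} proves Theorem~\ref{thm:growth} in a few lines. In classes (A) and (B) it is not available. The field is entire, so its restriction to a ball determines its spatial mean, and the laws of the restrictions of $f-\ell$ for different $\ell$ are mutually singular. In this sense every ball has infinite capacity.

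We replace the capacity by the \emph{number of linear measurements} of $f$ needed to determine the topology of its level set. Changing a non-zero level amounts to changing the variance of the field, and a complex variance costs $e^{Ct^2}$ per measurement. A real change of the variance of finitely many coefficients was used in \cite{BMM3} to study fluctuations. It remains to find an exploration whose number of measurements has an exponential tail. Uniform approximation of the field is too expensive for this. A critical value within $e^{-r}$ of the level has probability about $e^{-r}$, while learning a cell to that precision takes roughly $r^d$ measurements.

Our exploration measures a jet of fixed order $k$ at any point where the level set might still be singular. At such a point $y$, the $1$-jet of $f$ is within $u$ of a singular one, where $u$ is the current uncertainty. On the other hand, we show that given only the $1$-jets at the earlier points, the $1$-jet at $y$ fluctuates by at least $u^{C/k}$, which is much larger than $u$. Each measurement is thus paid for by an unlikely event. The fluctuation bound comes from extracting an approximate root of an entire function with the Ohsawa--Takegoshi theorem. This use of $L^2$ estimates is borrowed from the work of Bombieri \cite{Bom}, Waldschmidt \cite{Wal} and Demailly \cite{Dem}.

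The decay on the real line comes from Gaussian concentration for crossing thresholds, an object used in \cite{MRV,Mui}. For $\theta$ we also use inclusion--exclusion over surrounding contours, as in \cite{GP}.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:ext} describes the two complex changes of density and derives Theorem~\ref{thm:main} from Theorem~\ref{thm:growth} and a bound on bad blocks. Section~\ref{sec:expl} constructs the exploration and reduces Theorem~\ref{thm:growth} to a bound on the length of chains. These two bounds are proved in Sections~\ref{sec:bad} and \ref{sec:chains}, respectively. Section~\ref{sec:rpw} contains the proof of Theorem~\ref{thm:smooth}.

\section{Cameron--Martin space and analytic extension}\label{sec:ext}

Constants $c,C$ may depend on the field and on a compact range of levels, but never on $S$ or $H$. We write $J^kg(y)=(\partial^\alpha g(y))_{|\alpha|\le k}$. Jets and distances in $\R^d$ are measured in the maximum norm. By Bulinskaya's lemma, for each $\ell$ the function $f-\ell$ is almost surely regular on every $S$.

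Let $\cH$ be the Cameron--Martin space of $f$. In the presence of a spectral density, it consists of the real functions $h(x)=\int e^{i\xi\cdot x}\hat h(\xi)\,d\xi$ with $\|h\|_\cH^2=\int|\hat h|^2/\rho<\infty$. A \emph{measurement} is a finite linear combination $\Lambda$ of functionals $g\mapsto\partial^\alpha g(y)$. It satisfies
\begin{equation}\label{eq:var}
\Var\Lambda(f)=\sup\{\Lambda(h)^2:\|h\|_\cH\le1\}.
\end{equation}
If $|Y(f+h)-Y(f)|^2\le V\|h\|_\cH^2$ for all $h\in\cH$, then Gaussian concentration gives, for $t>0$,
\begin{equation}\label{eq:conc}
\Ex[e^{t(Y-\Ex Y)}]\le e^{t^2V/2}\qquad\text{and}\qquad\Pr[Y\ge\Ex Y+t]\le e^{-t^2/2V}.
\end{equation}
Summing the Sobolev inequality of order $\lfloor d/2\rfloor+1$ over all cells $Q$ and using Plancherel's identity, we get
\begin{equation}\label{eq:sob}
\sum_Q\sup_Q|\partial^\alpha h|^2\le C\|h\|_\cH^2\,\sup_\xi\,(1+|\xi|)^{d+2}|\xi|^{2|\alpha|}\rho(\xi).
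\end{equation}

The number of critical points of $f$ in a cell has a finite second moment. This is a case of the theorem of Gass \& Stecconi \cite{GS} for $C^4$ fields with non-degenerate jets, which covers all admissible fields. For the random plane wave it follows from \cite{BCW}. The component of $\{f\neq\ell\}$ lying immediately inside a contour contains a critical point, so
\begin{equation}\label{eq:moment}
\sup_\ell\ \Ex\big[\#\{\text{contours at level $\ell$ in }[-n,n]^d\}^2\big]\le Cn^{2d}.
\end{equation}

The next lemma is standard and supplies all the topological functionals we need. Note that a contour lies in the interior of $S$ if and only if all the cells it meets belong to $S$.

\begin{lemma}\label{lem:isotopy}
For $g$ regular on $S$, list the contours of $\{g=0\}$ in the interior of $S$. Record for each its type, the set of cells it meets, and whether it surrounds the origin. This list is constant along every segment $(g_t)_{t\in[0,1]}$ of functions regular on $S$.
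\end{lemma}
\begin{proof}
Suppose $g_t(y)=0$, with $y$ in the relative interior of a face $\tau$. There is a coordinate direction $e_l$ parallel to $\tau$ with $\partial_lg_t(y)\ne0$. Near $(t,y)$, the vector field $v=-(\partial_tg_t/\partial_l g_t)e_l$ is tangent to all faces and solves $\partial_tg_t+v\cdot\nabla g_t=0$. Glue these fields by a partition of unity, using $v=0$ away from the zero set. The resulting flow preserves every face and maps $\{g_0=0\}\cap S$ onto $\{g_t=0\}\cap S$. The moving contours never meet the origin, which is a vertex of the grid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth} in class (C)]
Here we follow \cite[Proposition 2.1]{PS}. Since $\gamma<1$, there is a Gevrey function $\chi$ of integral $1$, supported in the unit ball, with $|\hat\chi|^2\le C\rho$. Let $h$ be the convolution of $\chi$ with the indicator of the $1$-neighborhood of $S$. Then $h=1$ on $S$ and $\|h\|_\cH^2\le C|S|$. Write $W(h)$ for the Wiener integral of $h$. As $H$ only depends on the restriction to $S$, the Cameron--Martin formula gives
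$$\Ex[H(f-\ell)]=\Ex\big[H(f)\exp\{-\ell W(h)-\tfrac12\ell^2\|h\|_\cH^2\}\big].$$
The right-hand side is entire in $\ell$, and its modulus at $\ell+it$ is at most $\exp\{\frac12t^2\|h\|_\cH^2\}$.
\end{proof}

In the other two classes we vary the variance instead. A topological functional is invariant under multiplication by positive constants, so for $\ell>0$,
\begin{equation}\label{eq:scale}
H(f-\ell)=H(s^{-1/2}f-1),\qquad s=\ell^2.
\end{equation}
An \emph{exploration} is a Borel rule that applies measurements to an input $g$ one at a time, each chosen in view of the previous results. After $q(g)$ measurements it stops and returns a bounded output $Z(g)$.

\begin{proposition}\label{prop:dilation}
Consider an exploration that stops almost surely on the input $s^{-1/2}f$, for every $s$ in an interval $J\subset(0,\infty)$. There are holomorphic functions $F_n$ on $\{\Re w>0\}$ such that, for $s\in J$ and $t\in\R$,
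$$\sum_{n\ge0}F_n(s)=\Ex[Z]\qquad\text{and}\qquad\sum_{n\ge0}|F_n(s+it)|\le\Ex\big[|Z|\,e^{t^2q/4s^2}\big],$$
where $Z$ and $q$ are evaluated at $s^{-1/2}f$. If $q$ is bounded, only finitely many $F_n$ are non-zero.
\end{proposition}
\begin{proof}
Orthonormalize the measurements as they are chosen, with respect to the covariance of $f$. Discard those whose result is almost surely a linear combination of the previous ones. This procedure does not involve $s$. The exploration now reads a sequence $\zeta_1,\zeta_2,\dots$ in which each term, given the previous ones, is a centered Gaussian variable of variance $1/s$. It stops after $n$ terms when $(\zeta_1,\dots,\zeta_n)$ belongs to a set $D_n$, and then returns $Z_n(\zeta_1,\dots,\zeta_n)$. Neither $D_n$ nor $Z_n$ depends on $s$. Define
$$F_n(w):=\Big(\frac w{2\pi}\Big)^{n/2}\int_{D_n}Z_n(\zeta)\,e^{-w|\zeta|^2/2}\,d\zeta.$$
The first identity is clear. Replacing $s$ by $s+it$ multiplies the modulus of the density by $(1+t^2/s^2)^{n/4}$, and $n\le q$.
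\end{proof}

We now state the input from percolation. An \emph{$R$-block} is a cube $Rj+[0,R]^d$ with $j\in\Z^d$. It is \emph{bad at level $\ell$} if $\{f\ge\ell\}$ connects it to a point at distance $R$ from it. The proof of the following result is given in Section~\ref{sec:bad}.

\begin{proposition}[Decay of bad blocks]\label{prop:bad}
Let $f$ be admissible, $\ell_1>\ell_*$ and $\varepsilon>0$. There is $R>0$ such that any $n$ given $R$-blocks are all bad at level $\ell_1$ with probability at most $\varepsilon^n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\ell_0>\ell_1>\ell_*$ and a small $\varepsilon>0$ depending only on $d$. Admissibility is invariant under dilations, so we may assume that $R=1$ in Proposition~\ref{prop:bad}. If a connected subset of $\{f\ge\ell_1\}$ meets more than $3^d$ cells, then all the cells it meets are bad. There are at most $C_d^n$ connected sets of $n$ cells containing $Q_0:=[0,1]^d$, with $C_d$ depending only on $d$. Hence $\{f\ge\ell_1\}$ has only bounded components and $\theta=0$ near $\ell_0$. Since $f$ and $-f$ have the same law, it is enough to prove that $c_\cT(\ell)$ and $\theta(-\ell)$ are analytic at $\ell_0$.

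Let $|H|\le1$ be topological on $S$, and let $F$ be the extension given by Theorem~\ref{thm:growth}, where we take $\delta<\ell_0-\ell_1$. Suppose that $|F|\le b$ on the real diameter of the disk. For any $\omega\in(0,1)$, the two-constants theorem gives $|F|\le\min(b,1)^{1-\omega}C^{\omega|S|}$ on a smaller disk $\mathbb D$ centered at $\ell_0$, which depends only on $\omega$ and $\delta$. We choose $\omega\le1/5$ with $C^\omega\le2$ and obtain
\begin{equation}\label{eq:two}
\sup_{\mathbb D}|F|\le2^{|S|}b^{4/5}.
\end{equation}

Let $N_S$ be the number of contours at level $\ell$ with type in $\cT$ whose set of cells is exactly $S$. By stationarity,
$$c_\cT(\ell)=\sum_{S\ni Q_0\text{ connected}}\frac1{|S|}\sum_{m\ge1}\Pr[N_S\ge m].$$
The events $\{N_S\ge m\}$ are topological by Lemma~\ref{lem:isotopy}. For $|S|=n$ and $\ell\ge\ell_1$, Proposition~\ref{prop:bad} and \eqref{eq:moment} give
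$$\Pr[N_S\ge m]\le\min\big(\varepsilon^{n-3^d},\,Cn^{2d}m^{-2}\big)\le Cn^{2d}\varepsilon^{n/4}m^{-3/2}.$$
By \eqref{eq:two}, the extension of this term is at most $Cn^{2d}2^n\varepsilon^{n/5}m^{-6/5}$ on $\mathbb D$. The series therefore converges uniformly on $\mathbb D$ once $2C_d\varepsilon^{1/5}<1$.

We turn to $\theta$. For $\ell\ge\ell_1$, every unbounded component of $\{f\ne\ell\}$ lies in $\{f<\ell\}$. Thus $1-\theta(-\ell)$ is the probability that some contour at level $\ell$ surrounds the origin. Let $I_T$ be the indicator that such a contour exists in the interior of $T$, and set
$$H_S:=\sum_{T\subset S}(-1)^{|S\setminus T|}I_T,\qquad\text{so that}\qquad I_T=\sum_{S\subset T}H_S.$$
The functional $H_S$ is topological and bounded by $2^n$, where $n=|S|$. It vanishes unless each cell of $S$ meets a surrounding contour in the interior of $S$, because otherwise its terms cancel in pairs. This has two consequences when $H_S\ne0$.

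First, each of these contours crosses the segment $[0,n]e_1$, so $S$ becomes connected after adding $n$ cells along that segment. This leaves at most $(C_d')^n$ possible sets $S$. Second, a surrounding contour meeting at most $3^d$ cells stays within distance $3^d$ of the origin. So all but a bounded number of cells of $S$ are bad, and $\Ex|H_S|\le C2^n\varepsilon^n$.

Applying \eqref{eq:two} to $2^{-n}H_S$ bounds the extension of $\Ex[H_S]$ by $C4^n\varepsilon^{4n/5}$ on $\mathbb D$. For $\varepsilon$ small, $\sum_S\Ex[H_S]$ converges absolutely and uniformly there. Letting $T$ increase to $\R^d$ identifies the sum with $1-\theta(-\ell)$ for real $\ell$.
\end{proof}

\section{Exploration of entire fields}\label{sec:expl}

In this section and the next, $f$ is of class (A) or (B). We set $\beta=\gamma/(\gamma-1)$ in the first case and $\beta=1$ in the second. We fix $S$ and write $\varphi=f/\ell$, where $\ell$ ranges over a compact neighborhood of $\ell_0$ in $(0,\infty)$. The decay of $\rho$ implies that $\varphi$ is almost surely \emph{real entire}, meaning entire on $\C^d$ and real on $\R^d$.

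\subsection{Exceptional coefficients}

Finitely many measurements can only determine the topology if they come with a priori bounds. For $i=(j,\alpha)\in\Z^d\times\mathbb N^d$ define
$$L_i(g):=\frac{\partial^\alpha g(j)}{D^{|\alpha|+1}(\alpha!)^{1-1/\beta}}\qquad\text{and}\qquad A_i:=1+|\alpha|+\dist(j,S).$$
The supremum in \eqref{eq:sob} is at most $C^{2|\alpha|+2}(\alpha!)^{2-2/\beta}$. We can therefore fix $D$ so large that $\sum_iL_i(h)^2\le\|h\|_\cH^2$. By \eqref{eq:var}, this means that $\Var\sum_i c_iL_i(f)\le\sum_i c_i^2$.

The \emph{exceptional set} of $g$ is $\cE(g):=\{i:|L_i(g)|>A_i\}$. If a finite non-empty set $X$ is contained in $\cE(\varphi)$, then $\sum_{i\in X}\pm A_iL_i(\varphi)>\sum_{i\in X}A_i^2$ for some choice of signs. This has probability at most $\prod_{i\in X}2e^{-\ell^2A_i^2/2}$. Summing over $X$, we find for every $b>0$ that
\begin{equation}\label{eq:exc}
\Ex\big[(1+b)^{|\cE(\varphi)|}\big]\le\prod_i\big(1+2be^{-\ell^2A_i^2/2}\big)\le e^{Cb|S|}.
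\end{equation}

Let $\cK$ be the set of real entire functions $F$ such that $|L_i(F)|\le2A_i$ for all $i$. Expand $F$ at a lattice point nearest to $\Re z$, and use $\sum_nx^n(n!)^{-1/\beta}\le Ce^{Cx^\beta}$. This gives
\begin{equation}\label{eq:K}
|F(z)|\le C\big(1+\dist(\Re z,S)\big)e^{C|\Im z|^\beta},\qquad F\in\cK,\ z\in\C^d.
\end{equation}
By Cauchy's estimates, derivatives of any fixed order satisfy a bound of the same form.

\subsection{Chains and the exploration}

We fix $\eta:=1/(6(d+1))$ and a large integer $k$, to be chosen in Lemma~\ref{lem:root} independently of $S$. For a site $(\tau,y)$, let $\Delta_g(\tau,y)$ be the maximum of $|g(y)-1|$ and of the numbers $|\partial_lg(y)|$ with $e_l$ parallel to $\tau$. Thus $g-1$ is regular on $S$ if and only if $\Delta_g$ has no zero.

\begin{definition}[Chains]\label{def:chain}
The \emph{uncertainties} of a sequence of sites $(\tau_j,y_j)_{j\le n}$ are the numbers
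$$u_j:=\sup\big\{|J^1F(y_j)|:\ F\in\cK,\ J^kF(y_1)=\dots=J^kF(y_{j-1})=0\big\}.$$
The sequence is a \emph{chain} for $g$ if $\Delta_g(\tau_j,y_j)\le u_j$ for every $j$.
\end{definition}

The following estimate is the core of the paper. We prove it in Section~\ref{sec:chains}.

\begin{proposition}[Decay of chains]\label{prop:chain}
There is a random variable $N$ with $\Ex[e^{N/4}]\le C^{|S|}$ such that, almost surely, every chain for $\varphi$ has length at most $N$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:growth} in classes (A) and (B)]
To each finite set of indices $X$ we attach an exploration, which proceeds as if the exceptional set of its input $g$ were $X$. It starts by measuring $L_i(g)$ for $i\in X$. At any stage, a \emph{candidate} is a real entire function $g'$ that agrees with all the results obtained so far and satisfies $|L_i(g')|\le A_i$ for $i\notin X$. The candidates form a convex set, and the difference of two candidates belongs to $\cK$. The exploration repeats the following step.
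\begin{quote}
If $\Delta_{g'}(\tau,y)=0$ for some candidate $g'$ and some site $(\tau,y)$, take the lexicographically first such site and measure $J^kg(y)$. Otherwise stop.
\end{quote}
When it stops, $g'-1$ is regular for all candidates $g'$. By convexity, $H(g'-1)$ is then the same for all of them. This value is the output $Z_X(g)$, and we set $Z_X(g)=0$ if no candidate is left. The set of candidates is compact for locally uniform convergence, and depends upper semicontinuously on the points and results of the measurements. So the first site exists and the rule is Borel. The rule does not depend on $\ell$.

We claim that, for any input $g$, the sites chosen form a chain for $g$, except possibly for the last one. Suppose that $(\tau_j,y_j)$ was chosen because of the candidate $g'$, and that it is not the last site. Then some candidate $g''$ survives the measurement at $y_j$. The difference $g''-g'$ lies in $\cK$ and has zero $k$-jet at $y_1,\dots,y_{j-1}$, whence
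$$\Delta_g(\tau_j,y_j)=\Delta_{g''}(\tau_j,y_j)\le|J^1(g''-g')(y_j)|\le u_j.$$
This proves the claim. On the input $\varphi$, the exploration thus makes at most $|X|+C_1(N+1)$ measurements, where $C_1$ is the dimension of a $k$-jet.

If $\cE(\varphi)=X$, then $\varphi$ is always a candidate and $Z_X(\varphi)=H(\varphi-1)$. The event $\{\cE(\varphi)=X\}$ involves infinitely many measurements, so we expand it by inclusion--exclusion:
\begin{equation}\label{eq:series}
H(\varphi-1)=\sum_{X\subset Y\text{ finite}}(-1)^{|Y\setminus X|}\,\mathbf 1_{Y\subset\cE(\varphi)}\,Z_X(\varphi).
\end{equation}
By \eqref{eq:exc}, this series converges absolutely in $L^1$. Its term of index $(X,Y)$ is the output of an exploration with at most $2|Y|+C_1(N+1)$ measurements. Let $F_{X,Y,n}$ be the functions that Proposition~\ref{prop:dilation} associates with it. Take $s=\ell^2$, and $t$ so small that $\lambda:=t^2/4s^2$ satisfies $e^{2\lambda}\le2$ and $C_1\lambda\le1/8$. Then
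$$\sum_{X,Y,n}|F_{X,Y,n}(s+it)|\le\Ex\Big[e^{(N+1)/8}\sum_{X\subset Y\subset\cE(\varphi)}2^{|Y|}\Big]=\Ex\big[e^{(N+1)/8}\,5^{|\cE(\varphi)|}\big]\le C^{|S|},$$
by the Cauchy--Schwarz inequality, Proposition~\ref{prop:chain} and \eqref{eq:exc}. By Montel's theorem, the sum of the $F_{X,Y,n}$ is holomorphic on a neighborhood of $\ell_0^2$ that does not depend on $S$ or $H$. By \eqref{eq:scale} and \eqref{eq:series}, its composition with $z\mapsto z^2$ is the required extension.
\end{proof}

\section{Decay of chains}\label{sec:chains}

The proof of Proposition~\ref{prop:chain} relies on the following comparison between uncertainty and conditional variance. It is uniform in the number and the positions of the points.

\begin{lemma}\label{lem:root}
There exist an integer $k\ge2(d+1)/\eta$ and $c>0$ such that the following holds. Let $P\subset\R^d$ be finite, $y\in S$ and $u\in(0,1]$. Suppose that some $F\in\cK$ satisfies $J^kF=0$ on $P$ and $|J^1F(y)|\ge u$. Then the conditional covariance matrix of $J^1f(y)$ given $(J^1f(x))_{x\in P}$ is at least $c\,u^{2\eta}\,\mathrm{Id}$.
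\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
We sort the sites of a chain into scales. Let $\varepsilon_r:=\exp(-2^r)$, so that $\varepsilon_{r+1}=\varepsilon_r^2$. A site has \emph{scale} $r\ge1$ if its uncertainty lies in $(\varepsilon_r^2,\varepsilon_r]$, and scale $0$ if its uncertainty exceeds $\varepsilon_0^2$. Almost surely $\Delta_\varphi$ has no zero, so that every site of every chain has a scale. Call a sequence of sites \emph{$r$-free} if all its uncertainties exceed $\varepsilon_r^2$. Deleting sites can only increase the uncertainties of the others. Hence the sites of scale $r$ in a chain form an $r$-free sequence.

If $F\in\cK$, $x,y\in S$ and $J^kF(x)=0$, then $|J^1F(y)|\le C|x-y|^k$ by \eqref{eq:K} and Taylor's formula. Consequently,
\begin{equation}\label{eq:sep}
\text{the points of an $r$-free sequence are at mutual distance at least }c\,\varepsilon_r^{2/k}.
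\end{equation}
Since $2d/k\le\eta$, a cell contains at most $C\varepsilon_r^{-\eta}$ of them. Fix $r_0\ge1$ such that $c\,\varepsilon_r^{2/k}>\varepsilon_r$ for all $r\ge r_0$.

For a cell $Q$, let $M_Q:=\sup_Q|J^2\varphi|$. Assign each face to a cell of $S$ containing it. A site of scale $r$ is \emph{tame} if $r\ge r_0$ and the cell assigned to its face has $M_Q\le\varepsilon_r^{-\eta}$. The numbers $\varepsilon_r^{-\eta}$ grow at least geometrically, so the number of sites of a chain that are not tame is at most
$$N':=C\sum_{Q\in S}(1+M_Q).$$
By stationarity, $\Ex[N']\le C|S|$. By \eqref{eq:sob} and the Cauchy--Schwarz inequality, \eqref{eq:conc} applies to $N'$ with $V=C|S|$. Therefore
\begin{equation}\label{eq:wild}
\Ex[e^{N'/2}]\le C^{|S|}.
\end{equation}

We now count the tame sites of a given scale $r\ge r_0$ by coarse graining their positions. Partition each face of dimension $m$ into at most $C\varepsilon_r^{-m}$ \emph{pieces} of diameter at most $\varepsilon_r$. Pieces of different faces are regarded as different, and $m(p)$ denotes the dimension of the face of a piece $p$. By \eqref{eq:sep}, the sites of an $r$-free sequence occupy distinct pieces. For each set $\Pi$ of pieces that arises in this way, fix one deterministic $r$-free sequence occupying exactly $\Pi$. Let $E_\Pi$ be the event that $\Delta_\varphi\le(d+1)\varepsilon_r^{1-\eta}$ at all the sites of this fixed sequence.

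Suppose that the tame sites of scale $r$ of a chain occupy $\Pi$. We have $\Delta_\varphi\le\varepsilon_r$ at these sites, and $J^1\varphi$ varies by at most $d\varepsilon_r^{1-\eta}$ over each of their pieces. So $E_\Pi$ occurs. The number of these sites is thus at most
$$N_r:=\max\{|\Pi|:E_\Pi\text{ occurs}\}.$$

To estimate $\Pr[E_\Pi]$, reveal the $1$-jets along the fixed sequence in order. At a site of dimension $m$, the event confines $m+1$ coordinates of the jet to a cube of side $C\varepsilon_r^{1-\eta}$. By Lemma~\ref{lem:root} with $u=\varepsilon_r^2$, these coordinates have conditional density at most $C\varepsilon_r^{-2\eta(m+1)}$. Since $3\eta(m+1)\le1/2$, we get
$$\Pr[E_\Pi]\le\prod_{p\in\Pi}C\varepsilon_r^{(1-3\eta)(m(p)+1)}\le\prod_{p\in\Pi}C\varepsilon_r^{m(p)+1/2}.$$
It follows that
$$\Ex\big[e^{2^{r-1}N_r}\big]\le\sum_\Pi\varepsilon_r^{-|\Pi|/2}\,\Pr[E_\Pi]\le\prod_p\big(1+C\varepsilon_r^{m(p)}\big)\le C^{|S|},$$
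uniformly in $r$. H\"older's inequality with exponents $2^r$ yields $\Ex[\exp(\frac12\sum_{r\ge r_0}N_r)]\le C^{|S|}$. Together with \eqref{eq:wild} and the Cauchy--Schwarz inequality, this proves the proposition with $N:=N'+\sum_{r\ge r_0}N_r$.
\end{proof}

It remains to prove the lemma. We use the Ohsawa--Takegoshi theorem \cite{OT} in the form given by Ohsawa \cite{Ohs}, applied to a single point of $\C^d$. It states that if $\phi$ is plurisubharmonic on $\C^d$ and $\phi(y)>-\infty$, then there is an entire function $G$ with $G(y)=1$ and
\begin{equation}\label{eq:OT}
\int_{\C^d}\frac{|G(z)|^2e^{-\phi(z)}}{(1+|z-y|^2)^{d+1}}\,d\mathrm{vol}(z)\le C(d)\,e^{-\phi(y)}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:root}]
Set $a:=(d+1)/k\le\eta/2$. Given a Euclidean unit vector $v\in\R^{d+1}$, we shall construct $h\in\cH$ such that
\begin{equation}\label{eq:goal}
J^1h=0\text{ on }P,\qquad J^1h(y)=v,\qquad\|h\|_\cH\le Cu^{-2a}.
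\end{equation}
This is enough. Indeed, for any linear combination $\Lambda$ of the $1$-jets on $P$, \eqref{eq:var} then gives $\Var(v\cdot J^1f(y)-\Lambda(f))\ge\|h\|_\cH^{-2}\ge cu^{2\eta}$.

Among $F$ and its first derivatives, choose a function $F_1$ with $|F_1(y)|\ge u$. It satisfies $F_1(z)=O(|z-x|^k)$ near each $x\in P$. By \eqref{eq:K}, $|F_1(z)|\le C(1+|z-y|)e^{C|\Im z|^\beta}$. Let $G$ be given by \eqref{eq:OT} for $\phi=2a\log|F_1|$. Near $x\in P$, the weight $e^{-\phi}$ is at least a positive multiple of $|z-x|^{-2d-2}$. As the integral is finite and the real dimension is $2d$, both $G$ and its gradient vanish at $x$. The mean value inequality for $|G|^2$ on unit balls, combined with \eqref{eq:OT}, gives
\begin{equation}\label{eq:G}
|G(z)|\le Cu^{-a}(1+|z-y|)^{d+2}\exp\{C_2a|\Im z|^\beta\},
\end{equation}
where $C_2$ does not depend on $k$.

Next we localize $G$ in space and in frequency. Fix a ball $B(\xi_0,2b)$ on which $\rho$ is bounded below. Fix a function $\psi$ with $\psi(0)=1$ whose Fourier transform is smooth and supported in $B(0,b)$. Define
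$$h_1(z):=G(z)\,\psi(z-y)\,p(z-y),\qquad h_0(z):=e^{i\xi_0\cdot(z-y)}h_1(z),$$
where $p$ is the complex affine function for which $J^1h_0(y)=v$. Its coefficients are at most $Cu^{-a}$, because $G(y)=1$ and $|\nabla G(y)|\le Cu^{-a}$. By \eqref{eq:G} and the Paley--Wiener bound on $\psi$,
$$|h_1(z)|\le Cu^{-2a}(1+|z-y|)^{-d-1}\exp\{C_2a|\Im z|^\beta+b|\Im z|\}.$$
Moving the Fourier integral from $\R^d$ to $\R^d-it\xi/|\xi|$, we obtain
\begin{equation}\label{eq:fourier}
|\hat h_1(\xi)|\le Cu^{-2a}\inf_{t\ge0}\exp\{C_2at^\beta-t(|\xi|-b)\}.
\end{equation}
Note that $|\hat h_0(\xi)|=|\hat h_1(\xi-\xi_0)|$.

In class (B) we have $\beta=1$, and we take $k$ so large that $C_2a\le b$. Then $\hat h_1$ vanishes outside $B(0,2b)$, and so $\hat h_0$ is supported where $\rho$ is bounded below. In class (A), the infimum in \eqref{eq:fourier} equals $\exp\{-c_3a^{1-\gamma}(|\xi|-b)_+^\gamma\}$, where $c_3>0$ does not depend on $k$. For $k$ large, this decay beats the bound $1/\rho\le Ce^{C|\xi|^\gamma}$. In both cases $\int|\hat h_0|^2/\rho\le Cu^{-4a}$. Since $\rho$ is even, the function $h:=\Re h_0$ on $\R^d$ satisfies \eqref{eq:goal}.
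\end{proof}

\section{Decay of bad blocks}\label{sec:bad}

A \emph{shell} is the closed region between two concentric cubes. It is \emph{crossed at level $\ell$} if it contains a path in $\{f\ge\ell\}$ joining its two boundaries. The next lemma holds for any continuous Gaussian field.

\begin{lemma}\label{lem:shells}
Let $\sigma>0$, and let $U_1,\dots,U_N$ be shells, each crossed at level $\ell$ with probability at most $1/2$. Suppose that
\begin{equation}\label{eq:V}
\Big(\sum_{i\le N}\sup_{U_i}|h|\Big)^2\le C_0N\|h\|_\cH^2\qquad\text{for all }h\in\cH.
\end{equation}
Then they are all crossed at level $\ell+\sigma$ with probability at most $\exp\{-\sigma^2N/8C_0\}$.
\end{lemma}
\begin{proof}
Let $T_i$ be the supremum of the levels at which $U_i$ is crossed. Adding $h$ to the field changes $T_i$ by at most $\sup_{U_i}|h|$. So \eqref{eq:conc} applies to $Y:=\sum_i\min\{(T_i-\ell)_+,\sigma\}$ with $V=C_0N$. We have $\Ex[Y]\le\sigma N/2$, whereas $Y=\sigma N$ on the event in question.
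\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
Write $\ell_1=\ell+\sigma$ with $\ell>\ell_*$ and $\sigma>0$. For an integer $K$ and $r\ge2$, let $R=3Kr$. Attach to each $R$-block $B$ the $K$ shells
$$\{x:(3j-2)r\le\dist(x,B)\le3jr\},\qquad1\le j\le K.$$
They are all crossed at any level at which $B$ is bad. Cover the inner boundary of one of them by cubes of side $2r$ centered on that boundary. A union bound shows that it is crossed at level $\ell$ with probability at most $1/2$, provided that
\begin{equation}\label{eq:seed}
\pi_\ell(r)\le c(d)K^{1-d}.
\end{equation}
Among any $n$ blocks, at least $4^{-d}n$ have indices that agree modulo $4$. The shells attached to these blocks are at mutual distance at least $r$. In particular no cell meets two of them, and \eqref{eq:V} follows from \eqref{eq:sob} and the Cauchy--Schwarz inequality, with $C_0$ independent of $K$ and $r$. By Lemma~\ref{lem:shells},
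\begin{equation}\label{eq:peierls}
\Pr[\text{the $n$ blocks are bad at level }\ell+\sigma]\le\exp\{-c\,\sigma^2Kn\}.
\end{equation}
We first choose $K$ such that $e^{-c\sigma^2K}\le\varepsilon$, and then $r$ satisfying \eqref{eq:seed}, which is possible as $\ell>\ell_*$.
\end{proof}

Applying \eqref{eq:conc} and \eqref{eq:sob} to $\sum_{Q\in S}\sup_Qf$ shows in the same way that, for large $\ell$, the set $\{f\ge\ell\}$ meets $n$ given cells with probability at most $e^{-c\ell^2n}$. Hence $\ell_*<\infty$ for every admissible field.

\section{The random plane wave}\label{sec:rpw}

In this section $d=2$ and $\kappa(x)=J_0(|x|)$. Theorem~\ref{thm:smooth} follows from two lemmas, which play the roles of Proposition~\ref{prop:bad} and Theorem~\ref{thm:growth}. We write $S_n=[-n,n]^2$.

\begin{lemma}\label{lem:rpw1}
For every $\ell>0$, $\pi_\ell(r)$ tends to $0$ faster than any power of $r$.
\end{lemma}

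\begin{lemma}\label{lem:rpw2}
Let $I,I'\subset(0,\infty)$ be compact intervals, with $I$ in the interior of $I'$. There are constants $C$ and $(B_j)_{j\ge0}$ such that the following holds. If $|H|\le1$ is topological on $S_n$, then $\ell\mapsto\Ex[H(f-\ell)]$ is smooth on $I$, and for every integer $M\ge Cn$,
$$\sup_I\big|\partial_\ell^j\,\Ex[H(f-\ell)]\big|\le B_j\Big(M^j\sup_{I'}\Ex|H(f-\ell)|+e^{-M/2}\Big).$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
As before, it suffices to consider $c_\cT(\ell)$ and $\theta(-\ell)$ for $\ell\in I$. Call \emph{radius} of a contour the least $n$ such that it lies in the interior of $S_n$. Let $W_n$ be the number of contours with type in $\cT$ and radius $n$ whose lexicographically first cell is $Q_0$. Let $E_n$ be the event that the least radius of a contour surrounding the origin is $n$. Then
$$c_\cT(\ell)=\sum_{n,m\ge1}\Pr[W_n\ge m],\qquad1-\theta(-\ell)=\sum_{n\ge1}\Pr[E_n].$$
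These events are topological on $S_n$, and each forces a contour of diameter at least $n-2$ in $S_n$. By Lemma~\ref{lem:rpw1}, their probabilities are bounded on $I'$ by a sequence $b_n$ that decays faster than any power. Using \eqref{eq:moment} as well, we have $\Pr[W_n\ge m]\le Cn^3b_n^{1/4}m^{-3/2}$. Apply Lemma~\ref{lem:rpw2} with $M=\lceil C(n+\log m)\rceil$ to the first series and with $M=\lceil Cn\rceil$ to the second, for a large $C$. Both series then converge uniformly on $I$ after any number of differentiations.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rpw1}]
We have $|\kappa(x)|\le C|x|^{-1/2}$. For $N\le\sqrt r$ points at mutual distance at least $r$, this gives $\Var\sum_i\pm f(y_i)\le C_0N$. By \eqref{eq:var}, condition \eqref{eq:V} holds for at most $\sqrt r$ shells at mutual distance at least $r$. So \eqref{eq:seed} still implies \eqref{eq:peierls}, as long as $Kn\le\sqrt r$.

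Take $K=\lceil C\sigma^{-2}\rceil$ with $C$ large. Assume that $r$ is large, that $K\le r^{1/7}$, and that \eqref{eq:seed} holds at a level $\ell'$. Let $n=\lceil r^{1/3}\rceil$. By \eqref{eq:peierls}, a given block belongs to a connected set of $n$ blocks that are bad at level $\ell'+\sigma$ with probability at most $e^{-n}$. A path of diameter at least $r^2$ in $\{f\ge\ell'+\sigma\}$ produces such a set. A union bound over its first block yields
\begin{equation}\label{eq:step}
\pi_{\ell'+\sigma}(r')\le Cr^8\exp\{-r^{1/3}\}\qquad\text{for all }r'\in[r^2,r^4].
\end{equation}
We iterate this with $\ell_j=\ell(1-2^{-j-1})$, $\sigma_j=\ell_{j+1}-\ell_j$ and $r_j=r_0^{2^j}$. The corresponding $K_j$ are of order $4^j$. Since $\ell_*=0$, we can choose $r_0$ arbitrarily large such that the assumptions hold for $j=0$. If $r_0$ is large enough, \eqref{eq:step} at step $j$ implies the assumptions at step $j+1$. As $\pi_\ell\le\pi_{\ell_j}$ for all $j$, the lemma follows.
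\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rpw2}]
Extend $H$ by $0$ to functions that are not regular. Let $f_M$ be the Taylor polynomial of degree $M$ of $f$ at the origin, and let $Z_M:=H(f_M-\ell)$. Since $\Ex|\partial^\alpha f(0)|\le1$, for $M\ge Cn$ we have
$$\Ex\sup_{S_n}|J^1(f-f_M)|\le\sum_{i>M}\frac{i(2n)^i}{i!}\le e^{-10M}.$$
Set $\varepsilon=e^{-4M}$. If $Z_M\ne H(f-\ell)$, then the segment from $f_M-\ell$ to $f-\ell$ contains a function that is not regular. So either the supremum above exceeds $\varepsilon$, or there is a site $(\tau,y)$ at which $f-\ell$ and its derivatives along $\tau$ are all at most $\varepsilon$ in modulus.

Outside an event of probability $Cn^2\varepsilon$, we have $|J^2f|\le\varepsilon^{-1/8}$ on $S_n$. In the second case, the same quantities are then at most $C\varepsilon^{7/8}$ at some point of a fixed $\varepsilon$-net of $\tau$. The vector $J^1f(0)$ is non-degenerate. For a face of dimension $m\le2$, this last event therefore has probability at most $C\varepsilon^{-m+7(m+1)/8}\le C\varepsilon^{1/2}$. Summing over the faces, we conclude that
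\begin{equation}\label{eq:approx}
\Pr[Z_M\ne H(f-\ell)]\le e^{-M}\qquad\text{for }M\ge Cn\text{ and }\ell\in I'.
\end{equation}

As in \eqref{eq:scale}, both $Z_M$ and $Z_{M+1}-Z_M$ are functions of at most $CM^2$ measurements of $f/\ell$. If $Z$ denotes either of them, Proposition~\ref{prop:dilation} and Cauchy's estimate on disks of radius $c/M$ give
$$\sup_I|\partial_\ell^j\,\Ex[Z]|\le C^{j+1}j!\,M^j\sup_{I'}\Ex|Z|.$$
We apply this to each term of $H(f-\ell)=Z_M+\sum_{i\ge M}(Z_{i+1}-Z_i)$ and use \eqref{eq:approx}.
\end{proof}

\end{document}
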